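\documentclass[12pt]{article}
\usepackage[cm]{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{conjecture}{Conjecture}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\ddbar}{\sqrt{-1}\partial\dbar}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}

\begin{document}

\begin{center}
{\bf\Large Finite time extinction of the K\"ahler-Ricci flow with surgery}
\end{center}
\begin{center}
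Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\noindent{\bf Abstract} \ We determine when the K\"ahler-Ricci flow with surgery shrinks to a point in finite time. This happens exactly when the last variety is Fano and the evolving class on it is a multiple of its first Chern class. For a polarized projective variety $(X,H)$, the condition says that $H+TK_X$ has Iitaka dimension zero at the pseudo-effective threshold $T$. As a consequence, Tian's extinction conjecture holds, up to the choice of a model and a polarization, if terminal Fano varieties are allowed. With smooth Fano manifolds it fails in every dimension at least three.

\section{Introduction}

On a compact K\"ahler manifold $(X,\omega_0)$ of dimension $n$, the K\"ahler-Ricci flow
\begin{equation}\label{krf}
\frac{\partial\omega}{\partial t}=-\Ric(\omega),\qquad \omega|_{t=0}=\omega_0,
\end{equation}
stays smooth as long as the class $[\omega_0]+tK_X$ is K\"ahler \cite{TZ}. Here and below a divisor is identified with its curvature class, and factors of $2\pi$ are suppressed. The flow is said to become \emph{extinct} at time $T$ if the diameter goes to zero as $t\nearrow T$.

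Extinction at the first singular time is well understood. By Perelman's estimates \cite{SeT}, it occurs if $X$ is Fano and $[\omega_0]$ is a multiple of $c_1(X)$. Song \cite{So} proved the converse for integral classes, and Tosatti and Zhang \cite{ToZ} proved it for all classes when $n\le 3$. The transcendental base-point-free theorem of Hacon and Xie \cite{HX} extends the argument of \cite{So} to all K\"ahler classes. More recently, Jian and Song \cite{JS} identified the Gromov-Hausdorff limit of any smooth flow at its first singular time.

The first singular time is usually not the end of the flow. Song and Tian \cite{ST} continued \eqref{krf} through divisorial contractions and flips, as a weak flow on varieties with log terminal singularities. We recall this flow with surgery in Definition \ref{surgery}. Between surgeries $\omega(t)$ is a smooth metric on the regular part of the current variety. We write $\diam\omega(t)$ for the diameter of this Riemannian manifold, which is also that of its metric completion. The theorem of \cite{So} was motivated by the following conjecture of Tian \cite{Ti}.

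\begin{conjecture}\label{conj}
The projective manifolds whose K\"ahler-Ricci flow with surgery becomes extinct in finite time are exactly those birational to a Fano manifold.
\end{conjecture}

This is the form considered in \cite{So}; in \cite{ST} it is quoted with Fano varieties. Surfaces remain smooth under surgery \cite{SW}, so the results above apply to them. From dimension three on the varieties can become singular, and those results no longer apply. Our main theorem allows any number of surgeries in any dimension.

\begin{theorem}\label{main1}
Let $X$ be a compact K\"ahler manifold, or more generally a compact K\"ahler variety with log terminal singularities. Let $\omega(t)$, $0\le t<T<\infty$, be a K\"ahler-Ricci flow with surgery starting at $\omega_0$, and let $X_k$ be its last variety. The following are equivalent.
\begin{enumerate}
\item The flow becomes extinct at time $T$.
\item $X_k$ is Fano and, after the last surgery, $[\omega(t)]$ is proportional to $c_1(X_k)$.
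\item The class $[\omega_0]+TK_X$ on $X$ contains exactly one closed positive current.
\end{enumerate}
\end{theorem}

If $X$ is smooth, $[\omega_0]$ is integral and there is no surgery, this is the main theorem of \cite{So}. For any polarized variety, extinction can now be read off from the initial data.

\begin{corollary}\label{cor}
Let $X$ be a projective variety with log terminal singularities, and let $[\omega_0]=H$ be an ample $\mathbf Q$-divisor. Put $T=\sup\{t\mid H+tK_X \text{ is pseudo-effective}\}$. The flow with surgery becomes extinct in finite time if and only if $T<\infty$ and $\kappa(X,H+TK_X)=0$.
\end{corollary}

Theorem \ref{main1} rests on the following diameter estimates on a single singular variety.

\begin{theorem}\label{main2}
Let $\omega(t)$, $0\le t<T\le\infty$, be a maximal weak K\"ahler-Ricci flow with bounded initial potential on a compact K\"ahler variety $V$ with log terminal singularities.
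\begin{enumerate}
\item If $T<\infty$ and the limiting class is zero, then for $t$ near $T$,
$$\diam\omega(t)\le C\sqrt{(T-t)\,|\log(T-t)|}.$$
\item If $T<\infty$ and the limiting class is $\Phi^*[\omega_Y]$, where $\Phi:V\to Y$ is a contraction, $\omega_Y$ is K\"ahler and $\dim Y>0$, then $\omega(t)\ge c\,\Phi^*\omega_Y$ and $\diam\omega(t)\ge c>0$ for $t\ge T/2$.
\item If $K_V$ is semi-ample, then $\diam\omega(t)\ge c>0$ for large $t$. If moreover $\kappa(V,K_V)>0$, then $\diam\omega(t)\ge c\sqrt t$ for large $t$.
\end{enumerate}
\end{theorem}

To interpret Conjecture \ref{conj}, one has to allow a choice of the birational model and of the class. For example, a Hirzebruch surface $\mathbf F_m$ with $m\ge2$ is rational, but it admits no surgery and is not Fano, so no flow on it becomes extinct. The next theorem settles the conjecture with these choices allowed. A \emph{smooth model} of $X$ is a projective manifold birational to $X$.

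\begin{theorem}\label{main3}
Let $X$ be a projective manifold.
\begin{enumerate}
\item Some flow with surgery on some smooth model of $X$ becomes extinct in finite time if and only if $X$ is birational to a Fano variety with terminal singularities.
\item Every K\"ahler metric on every smooth model of $X$ generates such a flow if and only if, in addition, $X$ is not birational to a Mori fibre space with positive-dimensional base.
\item For every $n\ge3$ there is a projective $n$-fold which is not birational to any Fano manifold, although the flow with surgery from each of its K\"ahler metrics becomes extinct in finite time.
\end{enumerate}
\end{theorem}

Both directions of Theorem \ref{main1} come from one Faber-Krahn inequality, and Perelman's entropy is not used. The inequality is proved with an auxiliary Monge-Amp\`ere equation, a method due to Guo, Phong, Song and Sturm \cite{GPSS} (see also \cite{GT}). What matters here is that its constant depends only logarithmically on an upper bound for the volume form. This gives extinction on Fano varieties. The same inequality gives a maximum principle for subsolutions with logarithmic poles along the singular set, and with it the Schwarz lemma argument of \cite{So} can be run on a singular variety. An elliptic counterpart of this step, that singular K\"ahler-Einstein metrics dominate a K\"ahler form, was proved in \cite{CC}.

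\begin{remark}
When $V$ is smooth, Perelman's bound has no logarithm, and we do not claim that the rate in Theorem \ref{main2}(1) is optimal. Theorems \ref{main1} and \ref{main2} need no projectivity or rationality, since the contractions are part of the data of a flow with surgery. We verify that this flow exists for every real ample class on a projective variety. For the K\"ahler minimal model program in transcendental classes we refer to \cite{HX}, which is not used in our proofs.
\end{remark}

\section{Weak flows and surgeries}

All varieties are irreducible, normal, compact and K\"ahler. Closed $(1,1)$-forms and currents are assumed to have local potentials. A contraction is a surjective holomorphic map with connected fibres. A Fano variety is a log terminal variety with $-K$ ample.

Let $V$ be a log terminal variety of dimension $n$, with regular part $V^\circ$ and a K\"ahler form $\omega_V$. Take a log resolution $\pi:W\to V$ which is an isomorphism over $V^\circ$, and an effective divisor $D$ with support $\pi^{-1}(V_{\rm sing})$ such that $-D$ is $\pi$-ample. We omit $\pi^*$ from the notation. For a suitable metric on $\mathcal O(D)$ and small $\delta>0$, the function $\rho=\delta\log|s_D|^2$ satisfies
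\begin{equation}\label{rho}
\rho\le-1,\qquad \omega_V+\ddbar\rho=\omega_W\quad\text{on }V^\circ,
\end{equation}
where $\omega_W$ is a K\"ahler form on $W$. If $V$ is smooth, take $W=V$ and $\rho=-1$.

A smooth Hermitian metric on $K_V$ defines a volume form $\mu$ on $V^\circ$, and $\chi=\ddbar\log\mu$ extends to a smooth form on $V$ in the class $K_V$. On $W$ we have $\mu=\prod|s_i|^{2a_i}\,dV$, where $dV$ is a smooth volume form, the $s_i$ define the components of $D$, and $a_i>-1$. In particular the density of $\mu$ lies in $L^p(W)$ for some $p>1$.

Let $\theta_0$ be a smooth closed semipositive form with $\int\theta_0^n>0$, such that the class of $\theta_t=\theta_0+t\chi$ is K\"ahler for small $t>0$. Let $T$ be the supremum of the times at which this class is K\"ahler, and let $\vp_0$ be a bounded $\theta_0$-psh function. The \emph{weak K\"ahler-Ricci flow} starting at $\theta_0+\ddbar\vp_0$ is $\omega(t)=\theta_t+\ddbar\vp$, where
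\begin{equation}\label{ma}
(\theta_t+\ddbar\vp)^n=e^{\dot\vp}\mu\quad\text{on }V^\circ\times(0,T),\qquad \vp(t)\to\vp_0\ \text{ in }L^1\text{ as }t\to0.
\end{equation}
Other choices of $\mu$ and of the reference form change $\vp$ by a smooth function on $V$ which is affine in $t$. So for a given $T'<T$ we may assume that $\theta_{T'}$ is K\"ahler, and then so is $\theta_t$ for $0<t\le T'$.

We recall the construction. Take $\ve_j\searrow0$ and smooth strictly $(\theta_0+\ve_j\omega_W)$-psh functions $\vp_{0,j}\searrow\vp_0$ on $W$. Let $\vp_j$ be the smooth solution on $W\times[0,T']$ of
\begin{equation}\label{approx}
\omega_j^n=e^{\dot\vp_j}\prod(|s_i|^2+\ve_j)^{a_i}\,dV,\qquad
\omega_j=\theta_t+\ve_j\omega_W+\ddbar\vp_j,\qquad \vp_j(0)=\vp_{0,j}.
\end{equation}
The following result is due to Song and Tian \cite{ST}; for this generality see \cite{BG,GZ,GLZ}.

\begin{proposition}\label{weak}
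The $\vp_j$ are uniformly bounded. They converge smoothly on compact subsets of $V^\circ\times(0,T')$ to a solution of \eqref{ma}, which does not depend on the approximation.
\end{proposition}

Suppose that $T<\infty$ and that $[\theta_T]$ is the pullback of a K\"ahler class by a bimeromorphic contraction $\Phi:V\to Y$. Then the $C^0$ estimate in these references holds up to time $T$, and $\omega(t)$ converges to the pullback of a positive current on $Y$ with bounded potentials.

\begin{definition}\label{surgery}
Let $\omega_0$ be a positive current with bounded potentials in a K\"ahler class on $X$. A \emph{K\"ahler-Ricci flow with surgery} on $[0,T)$ consists of times $0=T_0<\dots<T_{k+1}=T<\infty$, log terminal varieties $X_0=X,X_1,\dots,X_k$, and maximal weak flows on $X_i\times[T_i,T_{i+1})$, the first starting at $\omega_0$, with the following properties.
\begin{enumerate}
\item For $i\le k$, the limiting class on $X_i$ is the pullback of a K\"ahler class by a contraction $\Phi_i:X_i\to Y_i$.
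\item For $i<k$, the map $\Phi_i$ is bimeromorphic, and there is a bimeromorphic morphism $\Phi_i^+:X_{i+1}\to Y_i$ which contracts no divisor and for which $K_{X_{i+1}}$ is relatively ample.
\item The flow on $X_{i+1}$ starts at the pullback of the limiting current on $Y_i$.
\end{enumerate}
\end{definition}

Divisorial contractions, where $X_{i+1}=Y_i$, and flips are the basic examples. Several extremal rays may be contracted at once, so the initial class need not be generic.

Note that $-K_{X_i}$ is $\Phi_i$-ample. Let $p_i:Z\to X_i$ be a common resolution and put
$$E_i=K_{Z/X_{i+1}}-K_{Z/X_i}=p_i^*K_{X_i}-p_{i+1}^*K_{X_{i+1}}.$$

\begin{lemma}\label{neg}
The divisor $E_i$ is effective and $p_{i+1}$-exceptional. If $X_i$ is terminal, so is $X_{i+1}$.
\end{lemma}

\begin{proof}
Over $Y_i$, the divisor $E_i$ is exceptional and $-E_i$ is nef. By the negativity lemma \cite[Lemma 3.39]{KM}, $E_i\ge0$, and its support contains every fibre of $Z\to Y_i$ that it meets. A curve mapping onto a curve in a fibre of $\Phi_i$ has negative intersection with $E_i$. Hence every divisor contracted by $\Phi_i$ occurs in $E_i$. Thus no discrepancy decreases, and the contracted divisors have positive discrepancy over $X_{i+1}$. Finally, $E_i$ is $p_{i+1}$-exceptional because $\Phi_i^+$ contracts no divisor.
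\end{proof}

Let $\alpha^i_t$ be the class of the flow on $X_i$, extended affinely to all $t$, so that $\alpha^0_t=[\omega_0]+tK_X$. The pullbacks of $\alpha_t^i$ and $\alpha_t^{i+1}$ agree at $t=T_{i+1}$. Therefore
\begin{equation}\label{classes}
p_0^*\alpha_t^0=p_k^*\alpha_t^k+\sum_{i<k}(t-T_{i+1})E_i .
\end{equation}
For $t\ge T_k$ the sum is effective and $p_k$-exceptional.

\begin{lemma}\label{rigid}
The class $\alpha^0_T$ contains exactly one closed positive current if and only if $Y_k$ is a point. If $\dim Y_k<n$, then $T$ is the largest $t$ for which $\alpha_t^0$ is pseudo-effective.
\end{lemma}

\begin{proof}
Let $p:Z\to V$ be a resolution and let $E\ge0$ be $p$-exceptional. Then $S\mapsto p^*S+[E]$ is a bijection from the positive currents in a class $[\theta]$ on $V$ to those in $p^*[\theta]+E$. Indeed, if $p^*\theta+[E]+\ddbar u\ge0$, then $u$ is $\theta$-psh outside an analytic subset of $V$ of codimension at least two, and it extends because $V$ is normal. By \eqref{classes}, the positive currents in $\alpha_t^0$ and in $\alpha_t^k$ are therefore in bijection for $t\ge T_k$.

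The zero class contains only the zero current. If $\dim Y_k>0$, the class $\alpha^k_T$ contains the pullbacks of many different K\"ahler forms. If $\dim Y_k<n$, every point of $X_k$ lies on a curve contracted by $\Phi_k$. For $t>T$ the class $\alpha_t^k$ is negative on these curves, so it contains no positive current.
\end{proof}

The next statement is a routine extension of the construction in \cite{ST}.

\begin{proposition}\label{exist}
Let $X$ be projective and log terminal, let $[\omega_0]=H$ be an ample $\mathbf R$-divisor, and let $T$ be as in Corollary \ref{cor}. The flow with surgery exists on $[0,T)$, with finitely many surgeries on each bounded interval. If $T<\infty$, then $\dim Y_k<n$. If in addition $H$ is rational, then $T\in\mathbf Q$ and $\kappa(X,H+TK_X)=\dim Y_k$.
\end{proposition}

\begin{proof}
At a finite singular time the limiting divisor $L$ on $X_i$ is nef, and $L-\ve K_{X_i}$ is ample for small $\ve>0$. So $L$ is semi-ample \cite[Theorem 3.9.1]{BCHM}, which gives $\Phi_i$. If $\Phi_i$ is birational, let $X_{i+1}$ be the canonical model of $X_i$ over $Y_i$ \cite[Theorem 1.2]{BCHM}. It is log terminal, it extracts no divisor from $X_i$, and $E_i$ is exceptional over it. As in Lemma \ref{neg}, every $\Phi_i$-exceptional divisor occurs in $E_i$, so $\Phi_i^+$ contracts no divisor. Proposition \ref{weak} then restarts the flow.

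By \eqref{classes}, $X_i$ is the ample model of $K_X+H/t$ for $T_i<t<T_{i+1}$, and it is not the ample model for any later $t$. Finiteness of ample models \cite[Corollary 1.1.5]{BCHM} shows that the $T_i$ do not accumulate. If the flow never stops, $H+tK_X$ is big for all $t$, and $T=\infty$. Otherwise it stops with $\dim Y_k<n$, and Lemma \ref{rigid} identifies the final time with $T$. For rational $H$, the $T_i$ are rational by the rationality theorem \cite{KM}. Then \eqref{classes} is a $\mathbf Q$-linear equivalence, and it gives the Iitaka dimension.
\end{proof}

\section{Estimates on a singular variety}

We return to a weak flow on one variety $V$. Write $\Delta=\tr_\omega\ddbar$ and $\Box=\partial_t-\Delta$. Riemannian metrics are normalized so that $\Delta$ is their Laplacian. Integrals are taken over $V^\circ$ unless stated otherwise. The first lemma is standard \cite{ST,BG}. We include the proof because the growth rate is needed.

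\begin{lemma}\label{basic}
We have $\ddot\vp\le n/t$. For each $[a,b]\subset(0,T)$ there is $C$ such that on $V^\circ\times[a,b]$,
$$|\vp|+|\dot\vp|\le C,\qquad \log\tr_\omega\omega_W\le C|\rho|.$$
If $T<\infty$, then $\vp$ and $\dot\vp$ are bounded above on $V^\circ\times[a,T)$.
\end{lemma}

\begin{proof}
Take $T'>b$. We work with \eqref{approx}, and $\Box$ refers to $\omega_j$. Since $\ddot\vp_j=\tr_{\omega_j}\dot\omega_j$,
$$\Box\ddot\vp_j=-|\dot\omega_j|^2\le-\ddot\vp_j^{\,2}/n .$$
Hence $\ddot\vp_j\le n/t$. The functions $\vp_j-nt\log t$ are then concave in $t$ and uniformly bounded, so $|\dot\vp_j|\le C$ on $[a/2,b]$. The last assertion follows by integrating $\ddot\vp\le n/t$.

Write $\omega_j^n=e^{\dot\vp_j+\psi_j^+-\psi_j^-}\omega_W^n$, where the smooth functions $\psi_j^\pm$ are independent of $t$ and satisfy $\ddbar\psi_j^\pm\ge-C\omega_W$ and $C\rho\le\psi_j^\pm\le C$. Put $u=\tr_{\omega_W}\omega_j$ and $S=\tr_{\omega_j}\omega_W$. The Aubin-Yau inequality gives
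$$\Box\log u\le CS+u^{-1}\tr_{\omega_W}(C\omega_W+\ddbar\psi_j^-)\le C'S+\Delta\psi_j^-,$$
where, as in \cite{Pa}, we used $\tr_{\omega_W}\beta\le u\tr_{\omega_j}\beta$ for $\beta\ge0$. Also $u\le CS^{n-1}\omega_j^n/\omega_W^n$. Thus $G=\log u+\psi_j^-$ satisfies $\Box G\le CS$ and $G\le C+(n-1)\log S$ on $[a/2,b]$.

Choose $\ve>0$ with $\theta_t\ge\ve\omega_V$ on this interval, and let
$$Q=(t-a/2)G-A(\vp_j-\ve\rho).$$
By \eqref{rho}, $\Box(\vp_j-\ve\rho)\ge\dot\vp_j-n+\ve S$. So $\Box Q\le C-S$ for a large fixed $A$. Since $Q\to-\infty$ along $D$, it attains its maximum. At that point either $t=a/2$ or $S\le C$, and in both cases $Q\le C$. Hence $\log u\le C|\rho|$ on $[a,b]$. Finally $S\le Cu^{n-1}\omega_W^n/\omega_j^n\le e^{C|\rho|}$, and we let $j\to\infty$.
\end{proof}

We will use the following form of Ko\l odziej's estimate \cite{EGZ,DGG,Pa}.

\begin{theorem}\label{kol}
Let $\theta$ be a smooth closed form with $0\le\theta\le A\omega_V$ and $\int\theta^n>0$. Let $g\ge0$ satisfy $\int g\,d\mu=1$ and $\|g\|_{L^2(\mu)}\le A$. Then
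$$(\theta+\ddbar u)^n=\Big(\int\theta^n\Big)g\mu,\qquad\sup u=0,$$
has a $\theta$-psh solution with $|u|\le C(V,\omega_V,\mu,A)$. If $\theta$ is K\"ahler and $g$ is constant, $u$ is smooth on $V^\circ$.
\end{theorem}

For the rest of this section, $\theta$ is a K\"ahler form with $A^{-1}\omega_V\le\theta\le A\omega_V$, and $B\ge2$. Constants may depend on $A$ and on the fixed data on $V$, but not on $B$. The proof of the next lemma is a subsolution argument of the kind used in \cite{GL}.

\begin{lemma}\label{log}
If $u$ is a bounded $\theta$-psh function with $(\theta+\ddbar u)^n\le B\mu$, then $\osc u\le C\log B$.
\end{lemma}

\begin{proof}
Assume $\sup u=0$. The uniform Skoda-Tian integrability theorem on $W$ and H\"older's inequality give a uniform $\gamma>0$ with $\int e^{-2\gamma u}d\mu\le C$. By Theorem \ref{kol} we can solve
$$(A^{-1}\omega_V+\ddbar v)^n=c\,e^{-\gamma u}\mu,\qquad -C\le v\le0,\qquad C^{-1}\le c\le C.$$
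Choose $M\le C\log B$ with $ce^{\gamma M}=2B$, and let $U=\{u<v-M\}$. On $U$ we have $u<-M$, so the comparison principle gives
$$2B\mu(U)\le\int_U(\theta+\ddbar v)^n\le\int_U(\theta+\ddbar u)^n\le B\mu(U).$$
Thus $u\ge v-M\ge -C-M$ almost everywhere, and therefore everywhere.
\end{proof}

Let $\mathcal K(A,B)$ be the set of K\"ahler metrics $\omega=\theta+\ddbar\psi$ on $V^\circ$ such that $\theta$ is as above, $\psi$ is smooth and bounded on $V^\circ$, and $\omega^n\le B\mu$. By Lemma \ref{basic}, on a compact subinterval of $(0,T)$ the flow stays in one such set.

The next lemma uses the fact that the singular set has codimension at least two.

\begin{lemma}\label{energy}
If $\omega\in\mathcal K(A,B)$, then $\int|\nabla\rho|^2\omega^n\le C\log B$.
\end{lemma}

\begin{proof}
We may assume that $V$ is singular, so $n\ge2$. Normalize $\sup\psi=0$ and put $u=\psi/A$ and $\omega'=\omega_V+\ddbar u\ge\omega/A$. For $L>1$ let $\rho_L=f_L(\rho)$, where $f_L$ is smooth and convex, $f_L(x)=x$ for $x\ge-L$, and $f_L$ is constant for $x\le-L-1$. Then $\rho\le\rho_L<0$, the form $d\rho_L$ has compact support in $V^\circ$, and $\beta=\omega_V+\ddbar\rho_L\ge0$. Set
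$$I_j=\int\ii\partial\rho_L\wedge\dbar\rho_L\wedge(\omega')^j\wedge\omega_V^{n-1-j}.$$
With $S_j=(\omega')^j\wedge\omega_V^{n-2-j}$, integration by parts gives
$$|I_{j+1}-I_j|=\Big|\int u\,(\beta-\omega_V)^2\wedge S_j\Big|
\le\|u\|_\infty\int(\beta+\omega_V)^2\wedge S_j=4\|u\|_\infty\int\omega_V^n.$$
By Lemma \ref{log} this is at most $C\log B$.

As a current on $W$, $\ddbar\rho$ equals $\omega_W-\omega_V$ plus a multiple of $[D]$. Since $\dim\pi(D)\le n-2$, we have $[D]\wedge\omega_V^{n-1}=0$. Using $0\le f_L'\le1$, we get
$$I_0\le\int\ii\partial\rho_L\wedge\dbar\rho\wedge\omega_V^{n-1}
=-\int_W\rho_L(\omega_W-\omega_V)\wedge\omega_V^{n-1}
\le\int_W|\rho|\,\omega_W\wedge\omega_V^{n-1}<\infty.$$
So $I_{n-1}\le C\log B$, and we let $L\to\infty$.
\end{proof}

Fix a smooth nonincreasing function $\xi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. The functions $\eta_L=\xi(|\rho|/L)$ have compact support in $V^\circ$ and increase to $1$. Lemma \ref{energy} gives
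\begin{equation}\label{cut}
\int\rho^2|\nabla\eta_L|^2\omega^n\le C\int_{\{|\rho|\ge L\}}|\nabla\rho|^2\omega^n\longrightarrow0\qquad\text{as }L\to\infty,
\end{equation}
and these integrals are bounded uniformly on $\mathcal K(A,B)$.

We now prove the Faber-Krahn inequality. Put $\nu=1/(2n)$ and $|U|=\int_U\omega^n/\int\omega^n$.

\begin{proposition}\label{fk}
Let $\omega\in\mathcal K(A,B)$, and let $f$ be a Lipschitz function with compact support in $V^\circ$. If $|\{f\ne0\}|\le v\le2^{-n}$, then
$$\int f^2\omega^n\le C\,v^{\nu}\log B\int|\nabla f|^2\omega^n.$$
\end{proposition}

\begin{proof}
Let $U=\{f\neq0\}$. We may assume $v=|U|>0$. Take a bounded $\theta$-psh solution of
$$(\theta+\ddbar u)^n=v^{-1}\mathbf 1_U\,\omega^n.$$
By Lemma \ref{log}, $w=u-\psi$ has oscillation at most $M=C\log(B/v)$. The mixed Monge-Amp\`ere inequality for bounded potentials \cite{Di} says that $(\theta+\ddbar u)\wedge\omega^{n-1}\ge v^{-1/n}\mathbf 1_U\omega^n$. So $h=\sup w-w+M$ satisfies
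$$M\le h\le2M,\qquad -\Delta h\ge n(v^{-1/n}\mathbf 1_U-1)$$
in the sense of distributions on $V^\circ$. Bounded psh functions lie in $W^{1,2}_{\rm loc}$, so we may test this inequality with $f^2/h$. Since $v^{-1/n}\ge2$,
$$\frac{nv^{-1/n}}{4M}\int f^2\omega^n\le\int\Big\langle\nabla\frac{f^2}{h},\nabla h\Big\rangle\omega^n
=\int\Big(|\nabla f|^2-\Big|\nabla f-\frac fh\nabla h\Big|^2\Big)\omega^n\le\int|\nabla f|^2\omega^n.$$
It remains to note that $\log(B/v)\le Cv^{-\nu}\log B$.
\end{proof}

\section{The case when the limiting class is zero}

A Faber-Krahn inequality bounds the volume of balls from below, by a well-known iteration (see \cite{Gr}). We keep track of the constant.

\begin{proposition}\label{diam}
If $\omega\in\mathcal K(A,B)$, then $\diam(V^\circ,\omega)\le C\sqrt{\log B}$, with $C$ independent of $B$.
\end{proposition}

\begin{proof}
Fix $x\in V^\circ$ and let $v(r)=|\{d(x,\cdot)<r\}|$. Suppose that $v(r)\le2^{-n}$. Apply Proposition \ref{fk} to $\eta_L(r-d(x,\cdot))_+$ and let $L\to\infty$, using \eqref{cut}. With $\Lambda=C\log B$ we obtain
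$$v(r)^{1+\nu}\ge\frac{r^2}{4\Lambda}\,v(r/2).$$
The same holds at all smaller radii, so
$$\log v(r)\ge\sum_{j=1}^N(1+\nu)^{-j}\log\frac{r^2}{4^j\Lambda}+(1+\nu)^{-N}\log v(2^{-N}r).$$
The metric is smooth near $x$, so the last term tends to zero. Hence $v(r)\ge c_n(r^2/\Lambda)^{1/\nu}$.

This is impossible for $r=C_n\sqrt\Lambda$ with $C_n$ large. So every ball of that radius has normalized volume greater than $2^{-n}$, and there cannot be $2^n$ disjoint such balls. Since $V^\circ$ is connected, its diameter is at most $2^{n+1}r$.
\end{proof}

\begin{corollary}\label{fano}
If $T<\infty$ and $[\theta_T]=0$, then $V$ is Fano and $\diam\omega(t)\le C\sqrt{(T-t)|\log(T-t)|}$ for $t$ near $T$.
\end{corollary}

\begin{proof}
We have $[\omega(t)]=(T-t)c_1(V)$. So $c_1(V)$ contains a K\"ahler form $\theta$, and $-K_V$ is ample. For each $t$, the metric $\omega(t)/(T-t)$ has a bounded potential with respect to $\theta$. By Lemma \ref{basic}, $\omega(t)^n\le C\mu$ for $t\ge T/2$. Therefore $\omega(t)/(T-t)\in\mathcal K(A,C(T-t)^{-n})$ with $A$ fixed, and Proposition \ref{diam} applies.
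\end{proof}

\section{The case when the limiting class is not zero}

The quantity in the Schwarz lemma is only known to be bounded above by $C|\rho|$, so a barrier $\ve\rho$ does not force it to attain a maximum. We use the following proposition instead. Its proof follows the derivation of mean value inequalities from Faber-Krahn inequalities in \cite{Gr}, and \eqref{cut} removes the singular set.

\begin{proposition}\label{max}
Let $[a,b]\subset(0,T)$ and let $F:V^\circ\times[a,b]\to[-\infty,\infty)$ be continuous, with $F\le C|\rho|$. Suppose that $F$ is smooth and $\Box F\le0$ on $\{F>0\}$. Then $\sup_{V^\circ}F_+(\cdot,t)$ is nonincreasing on $[a,b]$ and finite for $t>a$.
\end{proposition}

\begin{proof}
The measures $m_t=t^{-n}\omega(t)^n$ decrease in $t$, because $\ddot\vp\le n/t$. For $l>0$ put $F_l=(F-l)_+$ and $J_l(t)=\int F_l^2\,dm_t$. This is finite, since $m_t\le C\mu$ and $\rho\in L^2(\mu)$. Integration by parts gives
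\begin{equation}\label{en}
\frac d{dt}\int\eta_L^2F_l^2\,dm_t\le-2\int|\nabla(\eta_LF_l)|^2dm_t+2\int F_l^2|\nabla\eta_L|^2dm_t.
\end{equation}
By \eqref{cut} and dominated convergence, the last term tends to zero in $L^1([a,b])$ as $L\to\infty$. Hence $J_l$ is nonincreasing. In particular it stays zero once it vanishes, which proves the monotonicity of the supremum.

For large $l_0$ we have $|\{F(\cdot,t)>l_0\}|\le2^{-n}$ for all $t\in[a,b]$. Let $l'>l\ge l_0$ and $a\le s<s'\le b$. For $t\in[s,s']$,
$$m_t(\{F>l'\})\le(l'-l)^{-2}J_l(s).$$
If $J_l(s)>0$, apply Proposition \ref{fk} to $\eta_LF_{l'}$ in \eqref{en}, integrate in time and let $L\to\infty$. Using $e^{-x}\le1/x$, we get
$$J_{l'}(s')\le J_{l'}(s)\exp\big(-c(s'-s)(l'-l)^{2\nu}J_l(s)^{-\nu}\big)
\le\frac{C\,J_l(s)^{1+\nu}}{(s'-s)(l'-l)^{2\nu}}.$$
The final bound is also true if $J_l(s)=0$.

Fix $t>a$, and set $l_j=l_0+1-2^{-j}$, $t_j=t-2^{-j}(t-a)$ and $y_j=J_{l_j}(t_j)$. Since $2\nu\le1$,
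$$y_{j+1}\le C(t-a)^{-1}4^j\,y_j^{1+\nu},$$
with $C$ independent of $l_0$. As $l_0\to\infty$, $y_0=J_{l_0}(a)\to0$. For large $l_0$, induction therefore gives $y_j\le4^{-j/\nu}y_0$. Since $J_{l_0+1}(t)\le y_j$ for all $j$, we conclude that $F(\cdot,t)\le l_0+1$.
\end{proof}

Let $\Phi:V\to Y$ be holomorphic, let $\omega_Y$ be a K\"ahler form on $Y$, and put $\Theta=\Phi^*\omega_Y$. Locally $\omega_Y$ is the restriction of a K\"ahler metric on an open subset of $\mathbf C^N$, and finitely many such charts of bounded curvature cover $Y$. The local computation of the parabolic Schwarz lemma \cite[Section 4]{So} therefore gives a constant $K>0$, independent of $t$, such that
\begin{equation}\label{schwarz}
\Box\log\tr_\omega\Theta\le K\tr_\omega\Theta
\end{equation}
at all points of $V^\circ$ where $\Theta\ne0$.

\begin{proposition}\label{lower}
If $T<\infty$ and $[\theta_T]=[\Theta]$, then $\omega(t)\ge c\,\Theta$ for $T/2\le t<T$. If $\Phi$ is surjective and $\dim Y>0$, then also $\diam\omega(t)\ge c>0$ for these $t$.
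\end{proposition}

\begin{proof}
Write $\Theta=\theta_T+\ddbar f$ with $f$ smooth on $V$. As in \cite{Z}, the function
$$U=(T-t)\dot\vp+\vp+nt-f$$
satisfies $\Box U=\tr_\omega\Theta$. By \eqref{schwarz}, $F=\log\tr_\omega\Theta-KU$ satisfies $\Box F\le0$ wherever it is finite. Since $\Theta\le C\omega_W$, Lemma \ref{basic} gives $F\le C_b|\rho|$ on $[T/4,b]$ for each $b<T$. By Proposition \ref{max},
$$\sup F_+(\cdot,t)\le\sup F_+(\cdot,T/2)<\infty\qquad\text{for }T/2\le t<T.$$
By Lemma \ref{basic}, $U$ is bounded above on this interval. Hence $\tr_\omega\Theta\le C$.

If $\dim Y>0$, take a nonconstant smooth function $h$ with compact support in $Y_{\rm reg}$. Then $\ii\partial h\wedge\dbar h\le C\omega_Y$. So $h\circ\Phi$ is a nonconstant function on $V^\circ$ whose Lipschitz constant for $\omega(t)$ is bounded independently of $t$. This bounds the diameter from below.
\end{proof}

\section{The case when $K_V$ is semi-ample}

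In this case $T=\infty$. Proposition \ref{max} lets us adapt the estimates of Song and Tian \cite{ST2} for smooth varieties. After moving the origin of time to a positive time and changing the reference forms, we may assume that $\theta_0$ is K\"ahler, that $\mu(V)=1$, and that $\chi=\Phi^*\omega_Y$, where $\Phi:V\to Y$ is the Iitaka fibration of $K_V$. Lemma \ref{basic} remains valid. Let $\kappa=\dim Y$.

\begin{proposition}\label{long}
For large $t$, we have $\omega(t)\ge c\,\theta_0$ if $\kappa=0$, and $\omega(t)\ge c\,t\chi$ if $\kappa>0$.
\end{proposition}

\begin{proof}
For $s\ge1$, the volume $c_s=\int\theta_s^n$ is comparable to $s^\kappa$. Theorem \ref{kol}, applied to $\theta_s/s$, gives $u_s$, smooth on $V^\circ$, with $(\theta_s+\ddbar u_s)^n=c_s\mu$ and $|u_s|\le Cs$. For $t\ge s$ we have $\theta_t\ge\theta_s$, so the arithmetic-geometric mean inequality gives
$$\Box(\vp-u_s)\ge\dot\vp-n+n(c_se^{-\dot\vp})^{1/n}\ge\log c_s.$$
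By Proposition \ref{max}, $\inf(\vp-u_s)-t\log c_s$ is nondecreasing for $t\ge s$. In the other direction, Jensen's inequality gives $\frac d{dt}\int\vp\,d\mu\le\log c_t$. By compactness of normalized quasi-psh functions, $\sup\vp-\int\vp\,d\mu$ is at most $Ct$ for $t\ge1$, and at most $C$ if $\kappa=0$.

Suppose that $\kappa=0$, so that $\chi=0$. Taking $s=1$ shows that $\tilde\vp=\vp-t\log\int\theta_0^n$ is bounded for $t\ge1$. Since $\ddot\vp\le n/t$, it follows that $|\dot\vp|\le C$ for $t\ge2$. Apply \eqref{schwarz} to the identity map of $V$. The function $F=\log\tr_\omega\theta_0-(K+1)\tilde\vp$ then satisfies $\Box F\le C-\tr_\omega\theta_0$.

Suppose that $\kappa>0$, and put $\tilde\vp=\vp-\kappa t\log t$. Taking $s=t/2$ gives $\inf\tilde\vp(t)\ge\inf\tilde\vp(t/2)-Ct$ for $t\ge2$. Summing over dyadic times and using the upper bound, we find $|\tilde\vp|\le Ct$ for $t\ge1$. Together with $\ddot\vp\le n/t$, this gives $|\dot\vp-\kappa\log t|\le C$ for $t\ge2$. Since $\Box\dot\vp=\tr_\omega\chi$, the function
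$$F=\log(t\tr_\omega\chi)-(K+1)(\dot\vp-\kappa\log t)$$
satisfies $\Box F\le C/t-\tr_\omega\chi$.

In both cases there is a constant $C'$ such that $\Box F\le0$ wherever $t\ge2$ and $F>C'$. Lemma \ref{basic} and Proposition \ref{max}, applied to $F-C'$, bound $F$ from above for $t\ge3$. The proposition follows.
\end{proof}

\medskip
It remains to deduce the results stated in the introduction.

\begin{proof}[\bf Proof of Theorem \ref{main2}]
Parts (1) and (2) are Corollary \ref{fano} and Proposition \ref{lower}. Part (3) follows from Proposition \ref{long} by the Lipschitz function argument in the proof of Proposition \ref{lower}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main1} and Corollary \ref{cor}]
Each of the three conditions is equivalent to $Y_k$ being a point. For (1) this is Theorem \ref{main2} applied to $X_k$, and for (3) it is Lemma \ref{rigid}. Condition (2) holds exactly when the limiting class on $X_k$ is zero, which again means that $Y_k$ is a point.

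Extinction cannot occur at a nonsingular time, since the metrics then converge smoothly on the regular part. By Proposition \ref{lower} it cannot occur at a surgery time either. The corollary now follows from Proposition \ref{exist}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main3}]
We begin with a construction. Let $V$ be a terminal projective variety, and let $f:V\to S$ be a contraction onto a projective variety with $\dim S<n$ and $-K_V$ relatively ample. Choose an ample divisor $A$ on $S$ such that $f^*A-K_V$ is ample. Let $\pi:W\to V$ and $D$ be as in Section 2. For small rational $\ve>0$, the divisor $H=\pi^*(f^*A-K_V)-\ve D$ is ample, and
$$H+K_W=\pi^*f^*A+(K_{W/V}-\ve D).$$
The last term is exceptional, and it is effective because $V$ is terminal. So $H+K_W$ has Iitaka dimension $\dim S<n$, and the pseudo-effective threshold is $1$. By Corollary \ref{cor}, the flow on $(W,H)$ becomes extinct in finite time if and only if $S$ is a point.

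(1) If a flow on a smooth model becomes extinct, then its last variety is Fano by Theorem \ref{main1} and terminal by Lemma \ref{neg}. The converse is the construction above with $S$ a point.

(2) Necessity follows from (1) and the same construction. Conversely, let $X'$ be a smooth model of a terminal Fano variety. Then $H^2(X',\mathcal O)=0$, so every K\"ahler class on $X'$ is the class of an ample $\mathbf R$-divisor. Also $K_{X'}$ is not pseudo-effective. By Proposition \ref{exist}, the flow exists and ends with a Fano fibration $X_k\to Y_k$. If $\dim Y_k>0$, the minimal model program over $Y_k$ for a resolution of $X_k$ ends with a Mori fibre space whose base dominates $Y_k$ \cite[Corollary 1.3.3]{BCHM}. This is excluded by assumption, so $Y_k$ is a point and the flow becomes extinct.

(3) Let $V$ be the double cover of $\mathbf{CP}^n$ branched along a general hypersurface of degree $2n$ with one ordinary double point. It is a singular, terminal, $\mathbf Q$-factorial Fano variety of Picard number one. For $n\ge3$ it is birationally superrigid, which means that every birational map from $V$ to the total space of a Mori fibre space is an isomorphism (\cite{Pu}; see also \cite{CP} for $n=3$ and \cite{Ch} for $n\ge4$). By (2), the flow from every K\"ahler metric on a projective resolution of $V$ becomes extinct in finite time.

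Suppose that $f:M\dashrightarrow V$ is birational and that $M$ is a Fano manifold. Let $H$ be any ample $\mathbf Q$-divisor on $M$, with pseudo-effective threshold $T$. The minimal model program with scaling of $H$ ends with a Mori fibre space, and the transform of $H+TK_M$ is numerically trivial on its fibres. By superrigidity, the resulting birational map agrees with $f$ up to an isomorphism, and the base is a point. Hence $f$ extracts no divisor, and $f_*(H+TK_M)\equiv0$.

If $f$ contracts a prime divisor $E$, take $H=-K_M-\ve E$ with $\ve>0$ small and rational. Then $(T-1)K_V\equiv0$, so $T=1$ and $-\ve E$ is pseudo-effective, which is impossible. Thus $f$ is an isomorphism in codimension one, and $M$ has Picard number one. So $M$ is itself a Mori fibre space over a point, and $f$ is an isomorphism. This contradicts the fact that $V$ is singular.
\end{proof}

\begin{thebibliography}{BCHM}
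\small

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[BG]{BG} S. Boucksom and V. Guedj, \emph{Regularizing properties of the K\"ahler-Ricci flow}, in An introduction to the K\"ahler-Ricci flow, Lecture Notes in Math. 2086, Springer, 2013.

\bibitem[Ch]{Ch} I. Cheltsov, \emph{Double spaces with isolated singularities}, Sb. Math. 199 (2008).

\bibitem[CP]{CP} I. Cheltsov and J. Park, \emph{Sextic double solids}, Progr. Math. 282, Birkh\"auser, 2010.

\bibitem[CC+]{CC} Y. Chen, S.-K. Chiu, M. Hallgren, G. Sz\'ekelyhidi, T. D. T\^o and V. Tosatti, \emph{On K\"ahler-Einstein currents}, preprint, 2025.

\bibitem[DGG]{DGG} E. Di Nezza, V. Guedj and H. Guenancia, \emph{Families of singular K\"ahler-Einstein metrics}, J. Eur. Math. Soc. 25 (2023).

\bibitem[Di]{Di} S. Dinew, \emph{An inequality for mixed Monge-Amp\`ere measures}, Math. Z. 262 (2009).

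\bibitem[EGZ]{EGZ} P. Eyssidieux, V. Guedj and A. Zeriahi, \emph{Singular K\"ahler-Einstein metrics}, J. Amer. Math. Soc. 22 (2009).

\bibitem[Gr]{Gr} A. Grigor'yan, \emph{Heat kernel and analysis on manifolds}, AMS/IP, 2009.

\bibitem[GL]{GL} V. Guedj and C. H. Lu, \emph{Quasi-plurisubharmonic envelopes 3: solving Monge-Amp\`ere equations on Hermitian manifolds}, J. Reine Angew. Math. 800 (2023).

\bibitem[GLZ]{GLZ} V. Guedj, C. H. Lu and A. Zeriahi, \emph{Pluripotential K\"ahler-Ricci flows}, Geom. Topol. 24 (2020).

\bibitem[GT]{GT} V. Guedj and T. D. T\^o, \emph{K\"ahler families of Green's functions}, J. \'Ec. polytech. Math. 12 (2025).

\bibitem[GZ]{GZ} V. Guedj and A. Zeriahi, \emph{Regularizing properties of the twisted K\"ahler-Ricci flow}, J. Reine Angew. Math. 729 (2017).

\bibitem[GPSS]{GPSS} B. Guo, D. H. Phong, J. Song and J. Sturm, \emph{Diameter estimates in K\"ahler geometry}, Comm. Pure Appl. Math. 77 (2024); \emph{Sobolev inequalities on K\"ahler spaces}, preprint, 2023.

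\bibitem[HX]{HX} C. Hacon and L. Xie, \emph{On the K\"ahler MMP and the transcendental base-point-free theorem}, arXiv:2607.24986.

\bibitem[JS]{JS} W. Jian and J. Song, \emph{Type I estimates for the K\"ahler-Ricci flow II}, arXiv:2610.22941.

\bibitem[KM]{KM} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[Pa]{Pa} M. P\u{a}un, \emph{Regularity properties of the degenerate Monge-Amp\`ere equations on compact K\"ahler manifolds}, Chin. Ann. Math. Ser. B 29 (2008).

\bibitem[Pu]{Pu} A. Pukhlikov, \emph{Birational automorphisms of double spaces with singularities}, J. Math. Sci. 85 (1997).

\bibitem[SeT]{SeT} N. Sesum and G. Tian, \emph{Bounding scalar curvature and diameter along the K\"ahler Ricci flow (after Perelman)}, J. Inst. Math. Jussieu 7 (2008).

\bibitem[So]{So} J. Song, \emph{Finite time extinction of the K\"ahler-Ricci flow}, arXiv:0905.0939.

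\bibitem[ST1]{ST} J. Song and G. Tian, \emph{The K\"ahler-Ricci flow through singularities}, Invent. Math. 207 (2017).

\bibitem[ST2]{ST2} J. Song and G. Tian, \emph{Bounding scalar curvature for global solutions of the K\"ahler-Ricci flow}, Amer. J. Math. 138 (2016).

\bibitem[SW]{SW} J. Song and B. Weinkove, \emph{Contracting exceptional divisors by the K\"ahler-Ricci flow}, Duke Math. J. 162 (2013).

\bibitem[Ti]{Ti} G. Tian, \emph{New results and problems on K\"ahler-Ricci flow}, Ast\'erisque 322 (2008).

\bibitem[TZ]{TZ} G. Tian and Z. Zhang, \emph{On the K\"ahler-Ricci flow on projective manifolds of general type}, Chin. Ann. Math. Ser. B 27 (2006).

\bibitem[ToZ]{ToZ} V. Tosatti and Y. Zhang, \emph{Finite time collapsing of the K\"ahler-Ricci flow on threefolds}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 18 (2018).

\bibitem[Z]{Z} Z. Zhang, \emph{Scalar curvature behavior for finite-time singularity of K\"ahler-Ricci flow}, Michigan Math. J. 59 (2010).

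\end{thebibliography}

\end{document}
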